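\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[prop]{Definition}
\numberwithin{equation}{section}

\newcommand{\OO}{\mathcal{O}}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\tp}{\tilde{p}}
\newcommand{\tq}{\tilde{q}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Frac}{Frac}

\begin{document}

\title[Automorphisms of Weyl algebras]{Automorphisms of Weyl algebras which are not products of exponentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $A_n$ be the $n$-th Weyl algebra over a field $k$ of characteristic zero.
By a theorem of Dixmier, $\Aut(A_1)$ is generated by exponentials of locally nilpotent derivations.
We prove that this fails for every $n\geq 2$.
More precisely, $\Aut(A_n)$ maps onto a free group of rank $|k|$, and the kernel contains all locally finite automorphisms, all automorphisms induced by polynomial changes of coordinates, and $\Aut(A_{n-1})$.
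The same holds for the group of polynomial symplectomorphisms of $\mathbb{A}^{2n}$.
The homomorphism is obtained by attaching to each automorphism a finite ordered sequence of degree functions on $A_n$.
The method also gives non-linearizable actions of the quaternion group on the second complex Weyl algebra.
\end{abstract}

\maketitle

\section*{Introduction}

The study of automorphisms of Weyl algebras goes back to J. Dixmier \cite{Dix}.
He proved that over a field $k$ of characteristic zero, the automorphism group of the first Weyl algebra $A_1=k\langle p,q\rangle$ is generated by the exponentials $\exp(\lambda\ad p^j)$ and $\exp(\lambda \ad q^j)$.
This is the noncommutative counterpart of Jung's Theorem \cite{Jung}.
In fact $\Aut(A_1)$ is an amalgamated product, isomorphic to the group of area preserving automorphisms of the plane \cite{ML84,Alev}.
It follows that its finite subgroups are conjugate to linear groups.

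Much less is known about $A_n$ for $n\geq 2$, or about its classical limit, the polynomial Poisson algebra $P_n$ in $2n$ variables.
A. Belov-Kanel and M. Kontsevich \cite{BK} conjectured that $\Aut(A_n)$ and $\Aut(P_n)$ are isomorphic over $\mathbb{C}$.
They proved it for the \emph{tame} subgroups, which are generated by linear symplectic maps and by the exponentials $\exp(\ad h)$ where $h$ is a polynomial in $n$ commuting standard generators.
Tame automorphisms are dense in $\Aut(P_n)$ for the power series topology \cite{KGEYZ}.
Whether they exhaust $\Aut(A_n)$ is listed as an open problem in \cite[Problem P3]{KL} and in \cite{KGEYZ}.

The case of polynomial rings indicates that tame automorphisms should be too few.
The Nagata automorphism of $\mathbb{A}^3$ is not tame \cite{SU}, but it is the exponential of a locally nilpotent derivation.
This led to the exponential generators conjecture \cite[\S 2.1]{vdE}, and to the weaker question of generation by \emph{locally finite} automorphisms, that is, those whose iterates have bounded degree \cite{FM}.
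For Weyl algebras, the corresponding question is whether Dixmier's Theorem extends to higher rank once \emph{all} exponentials are allowed as generators.
Exhibiting an automorphism which is not tame does not answer it: one needs an invariant which vanishes on every exponential, although locally nilpotent derivations of $A_n$ are not classified.

We construct such an invariant.
To state the result, let $A$ denote either $A_n$ or $P_n$, automorphisms of $P_n$ being required to preserve the bracket.
By the \emph{coordinate subalgebra} we mean the polynomial ring $\OO(\mathbb{A}^n)\subset A$, where $A$ is viewed as the algebra of differential operators on $\mathbb{A}^n$ or of functions on its cotangent bundle.
We call an automorphism \emph{split} if it has the form $g_1\otimes g_2$ for a standard decomposition $A_n=A_r\otimes A_{n-r}$ or $P_n=P_r\otimes P_{n-r}$ with $0<r<n$.

\begin{theorem}\label{th:main}
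Let $k$ be a field of characteristic zero, let $n\geq 2$, and let $A=A_n$ or $P_n$.
There is a surjective homomorphism from $\Aut(A)$ to a free group of rank $|k|$ whose kernel contains:
\begin{enumerate}
\item every locally finite automorphism, and in particular the exponential of every locally nilpotent derivation of $A$;
\item every automorphism which maps the coordinate subalgebra onto itself;
\item every split automorphism.
\end{enumerate}
\end{theorem}

So $\Aut(A)$ is generated neither by exponentials nor by locally finite automorphisms, and a fortiori not by tame ones.
It is neither simple nor perfect, and every group of cardinality at most $|k|$ is one of its quotients.
The rank is the largest possible, since $\Aut(A)$ has cardinality $|k|$.
Assertions (2) and (3) show that the quotient is inherited neither from $\Aut(\mathbb{A}^n)$ nor from algebras of lower rank.
For the latter reason, it says nothing about stable tameness, a possibility raised in \cite{BK}.

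The proof rests on a family of degree functions on $A$, which we call \emph{walls}.
For such a degree function, the symbol of every ad-nilpotent element of positive degree is, up to a factor of degree zero, a power of a linear form in two variables.
Each system of Weyl generators thus determines a point on a projective line, its \emph{side} of the wall.
Two systems are separated by only finitely many walls, which come in a natural order.
Recording the orbits of the two sides at each of these walls gives a word in a free group.

The use of symbols for weighted degrees is due to Dixmier \cite{Dix}, and the passage to a locally nilpotent derivation of a graded ring is the technique of L. Makar-Limanov \cite{ML96}.
The closest earlier results known to us concern affine surfaces.
A. Dubouloz and S. Lamy \cite{DL} detect automorphisms outside the subgroup generated by algebraic subgroups by comparing the orbits of the base points of a map and of its inverse on a boundary curve.
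We use the same device, with sides in place of base points.
J. Blanc and A. Dubouloz \cite{BD} give surfaces for which the quotient by this subgroup contains a free group of uncountable rank.
These works rely on the birational geometry of surfaces.
Our arguments are algebraic and self-contained, and they treat $A_n$ and $P_n$ simultaneously.

A group which fixes a wall but none of its sides cannot be linearized.
This gives the following application.

\begin{theorem}\label{th:finite}
Assume in addition that $k$ contains a square root of $-1$.
Then $\Aut(A)$ contains pairwise non-conjugate subgroups $H_\lambda$, $\lambda\in k$, isomorphic to the quaternion group of order $8$, none of which is conjugate to a group of affine automorphisms.
\end{theorem}

Thus linearization of finite groups fails already for $A_2$, and for symplectic actions on $\mathbb{A}^4$.
For non-linearizable actions on $\mathbb{A}^4$ without a symplectic condition, see \cite{Sch,FMJ}.

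Section \ref{sec:deg} introduces the degree functions and the automorphisms that we use.
In Section \ref{sec:walls} we determine the symbols of ad-nilpotent elements and compare distinct walls.
Theorems \ref{th:main} and \ref{th:finite} are proved in Section \ref{sec:free}.
Section \ref{sec:ex} contains two examples, including explicit formulas in rank two.

\section{Degree functions on Weyl algebras}\label{sec:deg}

In this section we attach a degree function on $A$ to a pair of generators of a first Weyl algebra over a function field.
We then construct pairs which degenerate along two disjoint hypersurfaces.

\subsection{Notation}

Put $m=n-1\geq 1$ and $G=\Aut(A)$.
We write $[\ ,\ ]$ for the commutator in $A_n$ and for the bracket in $P_n$.
Derivations of $P_n$ are understood to be derivations of the bracket as well.
The standard generators are $t_1,\dots,t_m,\partial_1,\dots,\partial_m,p,q$, with
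\[
[\partial_i,t_i]=1,\qquad [q,p]=1,
\]
all other pairs commuting.
The coordinate subalgebra is $k[t_1,\dots,t_m,p]$.

Let $\OO=k[t_1,\dots,t_m]$ and $K=\Frac\OO$.
The centralizer of $\OO$ in $A$ is $B=\OO\langle p,q\rangle$.
We denote by $A_K$ and $B_K$ the localizations of $A$ and $B$ at $\OO\smallsetminus\{0\}$.

An element $u\in A$ is \emph{ad-nilpotent} if $\ad u$ is locally nilpotent on $A$.
Let $V_0$ be the $k$-span of $1$ and of the standard generators.
A \emph{frame} is a subspace $V=g(V_0)$ with $g\in G$.
Its elements are ad-nilpotent, and $[V,V]=k$.
The stabilizer of $V_0$ is the group of affine automorphisms.

We use two standard facts about a nonzero locally nilpotent derivation $E$ of a commutative domain $R\supset\mathbb{Q}$, see \cite[Chapter 1]{Fre}.
Neither requires $R$ to be finitely generated.
First, $\ker E$ is factorially closed: if it contains a nonzero product, then it contains the factors.
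Second, the localization of $R$ at $\ker E\smallsetminus\{0\}$ is a polynomial ring in one variable over $\Frac(\ker E)$.

\begin{lem}\label{lem:ext}
Let $C=\OO$ or $K$, and let $u,v$ be generators of the $C$-algebra $C\langle p,q\rangle$ with $[v,u]=1$.
Then there are elements $\xi_i\in\partial_i+C\langle p,q\rangle$, $i=1,\dots,m$, commuting with $u$ and $v$.
If $C=\OO$, there is an automorphism of $A$ which fixes each $t_i$ and maps $(p,q)$ to $(u,v)$.
\end{lem}

\begin{proof}
The monomials $u^iv^j$ form a $C$-basis of $C\langle p,q\rangle$, in which $\ad v$ and $-\ad u$ are the formal partial derivatives.
By the Poincar\'e Lemma, every $C$-linear derivation of $C\langle p,q\rangle$ is therefore inner.
Let $D_i$ be the derivation which applies $\partial/\partial t_i$ to the coefficients in this basis.
Then $\ad\partial_i-D_i$ is $C$-linear, hence equal to $\ad h_i$ for some $h_i\in C\langle p,q\rangle$.
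We take $\xi_i=\partial_i-h_i$.

The element $c_{ij}=[\xi_i,\xi_j]$ of $C\langle p,q\rangle$ commutes with $u$ and $v$, so it lies in $C$.
By the Jacobi identity, the form $\sum_{i<j}c_{ij}\,dt_i\wedge dt_j$ is closed.
If $C=\OO$ it is exact, and after adding elements of $\OO$ to the $\xi_i$ we may assume that they commute.
Then $(t_i,\partial_i,p,q)\mapsto(t_i,\xi_i,u,v)$ defines a surjective endomorphism of $A$.
It is injective because $A$ is noetherian.
\end{proof}

\subsection{The degree function of a pair}\label{sub:pair}

Let $x,y$ generate the $K$-algebra $B_K$, with $[x,y]=\Delta\in K^*$.
Lemma \ref{lem:ext} gives elements $\xi_i\in\partial_i+B_K$ commuting with $x$ and $y/\Delta$.
The ordered monomials $x^iy^j\xi_1^{\alpha_1}\cdots\xi_m^{\alpha_m}$ form a basis of the left $K$-vector space $A_K$.
Let $w$ be the degree for the weights
\[
w(K^*)=0,\qquad w(x)=w(y)=1,\qquad w(\xi_i)=2,
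\]
with $w(0)=-\infty$.
The brackets $[x,y]$, $[\xi_i,\xi_j]$ and $[\xi_i,K]$ lie in $K$, while $[\xi_i,x]=0$ and $[\xi_i,y]\in Ky$.
It follows that
\begin{equation}\label{eq:deg}
w(uv)=w(u)+w(v),\qquad w([u,v])\leq w(u)+w(v)-2 .
\end{equation}
The associated graded ring is the commutative polynomial ring $K[x,y,\xi_1,\dots,\xi_m]$.
It carries a Poisson bracket $\{\ ,\ \}$ of degree $-2$, with $\{x,y\}=\Delta$ and $\{\,\cdot\,,t_i\}=\partial/\partial\xi_i$.
We write $\bar u$ for the symbol of $u$, and we omit the bar for $x$, $y$, $\xi_i$ and elements of $K$.

\begin{lem}\label{lem:intrinsic}
The function $w$ is determined by the subspaces $K$ and $L=K+Kx+Ky$ of $A_K$.
\end{lem}

\begin{proof}
These are the sets of elements of degree at most $0$ and at most $1$.
We claim that $w(u)\leq 2$ if and only if $[u,K]\subset K$ and $[u,L]\subset L$.
One direction follows from \eqref{eq:deg}.
Conversely, suppose that $d=w(u)\geq 3$.
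If $\bar u$ involves $\xi_i$, then $[u,t_i]$ has degree $d-2\geq 1$.
If $\bar u\in K[x,y]$, then $[u,x]$ or $[u,y]$ has degree $d-1\geq 2$.
This proves the claim.
The lemma follows, since the filtration is generated by its terms of degree at most $2$.
\end{proof}

\subsection{Pairs with two special fibers}\label{sub:twist}

Put
\[
f=t_1\cdots t_m,\qquad a=\frac{1+f}{2},\qquad b=\frac{1-f}{2}.
\]
Then $a$ and $b$ are irreducible in $\OO$, and $a+b=1$.
Given polynomials $P,Q\in k[T]$ of degree at least $2$, we define elements of $B$ by
\begin{equation}\label{eq:xy}
x=Q(p)+bq,\qquad y=ap+bP(x).
\end{equation}
They generate $B_K$ over $K$, and they satisfy
\begin{equation}\label{eq:cong}
y\equiv P(x) \bmod aB,\qquad x\equiv Q(y) \bmod bB.
\end{equation}
We now define $\tp,\tq\in B_K$ by the symmetric equations
\begin{equation}\label{eq:tilde}
x=b\tp+aQ(y),\qquad y=P(\tp)-a\tq .
\end{equation}
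One computes successively
\begin{equation}\label{eq:brackets}
[x,p]=b,\qquad [x,y]=ab,\qquad [\tp,y]=a,\qquad [\tq,\tp]=1.
\end{equation}

The second congruence in \eqref{eq:cong} shows that $\tp\in B$.
Since $\tp\equiv x \bmod aB$, the first one shows that $\tq\in B$.
The same argument works in the other direction.
Indeed, by \eqref{eq:tilde} the algebra $\tilde B=\OO\langle\tp,\tq\rangle$ contains $x$ and $y$, and \eqref{eq:cong} holds with $\tilde B$ in place of $B$.
Hence $p=(y-bP(x))/a$ lies in $\tilde B$.
Since $p\equiv y\bmod b\tilde B$, so does $q=(x-Q(p))/b$.
Thus $\tilde B=B$.

\begin{definition}
We denote by $w_{P,Q}$ the restriction to $A$ of the degree function of the pair \eqref{eq:xy}.
We denote by $\varphi_{P,Q}$ an automorphism of $A$ which fixes each $t_i$ and maps $(p,q)$ to $(\tp,\tq)$.
It exists by Lemma \ref{lem:ext}.
\end{definition}

\begin{lem}\label{lem:low}
For $w=w_{P,Q}$, the set of elements of $A$ of degree at most $0$ is $\OO$, and the set of those of degree at most $1$ is $\OO\oplus\OO x\oplus\OO y$.
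\end{lem}

\begin{proof}
We have $A\cap K=\OO$ and $A\cap B_K=B$.
Since $\OO$ is factorial, it suffices to check that for each prime element $\pi$ of $\OO$, the images of $1,x,y$ in $B/\pi B$ are linearly independent over $\OO/\pi$.
If $\pi$ does not divide $ab$, this follows from $[x,y]=ab$.
Modulo $a$ we have $(x,y)\equiv(\tp,P(\tp))$, and modulo $b$ we have $(x,y)\equiv(Q(p),p)$.
In these two cases we conclude because $P$ and $Q$ have degree at least $2$.
\end{proof}

\section{Walls and their sides}\label{sec:walls}

We first show that the two special fibers force ad-nilpotent elements to have very simple symbols.
This allows us to define sides, and to prove the inequality which governs the relative position of two walls.

\subsection{Symbols of ad-nilpotent elements}

The next statement is false for the degree function of the pair $(q,p)$, since $\partial_1$ is then an ad-nilpotent element with symbol $\xi_1$.
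Its proof does not require a description of the graded ring of $A$.

\begin{prop}\label{prop:symbol}
Let $w=w_{P,Q}$, and let $u\in A$ be ad-nilpotent of degree $d>0$.
Then $\bar u=c\,\ell^d$ for some $c\in K^*$ and some linear form $\ell\in Kx+Ky$.
\end{prop}

\begin{proof}
Let $R\subset K[x,y,\xi_1,\dots,\xi_m]$ be the graded ring of $A$.
It is a graded Poisson subalgebra containing $\OO$, $x$ and $y$.
Consider the derivation $E=\{\bar u,\cdot\,\}$ of $R$.
For $z\in A$, the element $E^j(\bar z)$ is the class of $(\ad u)^j(z)$ in degree $w(z)+j(d-2)$.
So $E$ is locally nilpotent.
The main point is to show that $E(f)=0$.
Assume the contrary.

\smallskip
\emph{Step 1: one of $a$, $b$ is a uniformizer of a localization of $R$.}
A localization of $R$ is a polynomial ring $F[s]$ over $F=\Frac(\ker E)$.
In it, $a$ and $b=1-a$ are coprime polynomials of the same degree $N\geq1$, with opposite derivatives.
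If neither had a simple irreducible factor, each would share with $da/ds$ a factor of degree at least $N/2$.
This is impossible, since $da/ds$ has degree $N-1$.
So there is a prime ideal $\pp$ of $R$ such that $R_\pp$ is a discrete valuation ring with uniformizer $a$ or $b$.

Steps 2 to 4 only use \eqref{eq:cong} and $[x,y]=\pm ab$, which are symmetric under the exchange of $(a,x,P)$ with $(b,y,Q)$.
So we may assume that the uniformizer is $a$.

\smallskip
\emph{Step 2: $x/a\in R_\pp$.}
Let $r=\deg P\geq2$.
By \eqref{eq:cong}, the element $(P(x)-y)/a$ belongs to $A$.
Its symbol is a nonzero scalar multiple of $x^r/a$.
Thus $x$ is not a unit of $R_\pp$, so it is divisible by $a$ in this ring.

\smallskip
\emph{Step 3: $y/a\in R_\pp$.}
By Step 2, there is an element of $R\smallsetminus\pp$ whose product with $x$ lies in $aR$.
Since $x$ and $a$ are homogeneous, we may replace it by one of its homogeneous components outside $\pp$.
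It is then the symbol of an element $h\in A$, say of degree $e$.
For $j\geq0$, put
\[
I_j=aA+\{z\in A : w(z)\leq j\}.
\]
The relation $x\bar h\in aR$ says that $xh\in I_e$.

We claim that $z\mapsto xzh$ maps $I_j$ into $I_{j+e}$.
It preserves $aA$, because $x$ commutes with $a$.
If $w(z)\leq j$, then $(xh)z\in I_{j+e}$.
Moreover, $xzh-xhz$ vanishes in the Poisson case, and has degree at most $j+e-1$ in the Weyl case by \eqref{eq:deg}.
This proves the claim.

By induction $x^ih^i\in I_{ie}$ for all $i\geq0$.
Multiplying on the right by $h^{r-i}$, we get $x^ih^r\in I_{re}$ for $0\leq i\leq r$.
Hence $P(x)h^r\in I_{re}$, and \eqref{eq:cong} gives $yh^r\in I_{re}$.
But $yh^r$ has degree $re+1$.
Taking symbols, we find $y\bar h^r\in aR$, and so $y/a\in R_\pp$.

\smallskip
\emph{Step 4: conclusion.}
As a localization of $R$, the ring $R_\pp$ is stable under the Poisson bracket.
So it contains $\{x/a,y/a\}=\pm b/a$.
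This is absurd, because $b=1-a$ is a unit of $R_\pp$.

\smallskip
Thus $E(f)=0$.
Since $\ker E$ is factorially closed, $E(t_i)=0$ for all $i$.
This means that $\bar u$ does not involve any $\xi_i$, so it is a binary form of degree $d$ in $K[x,y]$.
Now $E$ induces a nonzero derivation of $\overline{K}[x,y]$, linear over the algebraic closure $\overline K$.
It is locally nilpotent because $x,y\in R$.
It kills $\bar u$, hence each linear factor of $\bar u$, and these factors are therefore proportional.
In characteristic zero, the unique root of $\bar u$ is defined over $K$.
\end{proof}

\subsection{Sides}

The group $G$ acts on degree functions by $(gw)(u)=w(g^{-1}u)$.

\begin{definition}
A \emph{wall} is a degree function on $A$ of the form $gw_{P,Q}$, where $g\in G$ and $P,Q\in k[T]$ have degree at least $2$.
\end{definition}

For a wall $w$, let $\OO_w$ and $L_w$ be the sets of elements of $A$ of degree at most $0$ and at most $1$.
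By Lemma \ref{lem:low}, $\OO_w$ is a polynomial ring in $m$ commuting variables, and $L_w/\OO_w$ is a free $\OO_w$-module of rank $2$.
The brackets of elements of $L_w$ form an ideal $J_w$ of $\OO_w$, generated by a product of two prime elements.
Every $v\in L_w$ is ad-nilpotent, since $\ad v$ lowers the degree.

\begin{definition}
A \emph{side} of $w$ is a line in the two-dimensional vector space
\[
\Frac(\OO_w)\otimes_{\OO_w}(L_w/\OO_w).
\]
If $u\in A\smallsetminus\OO_w$ is ad-nilpotent, its side $s_w(u)$ is the line spanned by the linear form $\ell$ of Proposition \ref{prop:symbol}.
\end{definition}

These notions depend only on the function $w$, so they are compatible with the action of $G$.

\begin{lem}\label{lem:bracket}
Let $u,v$ be ad-nilpotent elements of degrees $d,e>0$ for a wall $w$, with $s_w(u)\neq s_w(v)$.
Then for $0\leq j\leq d$, the element $(\ad v)^j(u)$ is nonzero, of degree $d+j(e-2)$.
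In particular $[u,v]\neq0$.
If $[u,v]\in\OO_w$, then $u,v\in L_w$ and $[u,v]\in J_w$.
\end{lem}

\begin{proof}
We may assume that $w=w_{P,Q}$.
Write $\bar u=c\,\ell^d$ and $\bar v=c'\ell'^{\,e}$, with $\{\ell,\ell'\}\in K^*$.
The bracket is $K$-bilinear on $K[x,y]$.
Applying $\{\bar v,\cdot\,\}$ to $\bar u$ a total of $j$ times therefore gives a nonzero $K$-multiple of $\ell^{d-j}\ell'^{\,j(e-1)}$.
This is the symbol of $(\ad v)^j(u)$.
The other assertions follow from the case $j=1$.
\end{proof}

Let $V$ be a frame.
It is not contained in $\OO_w$, since its elements do not all commute.
As $[V,V]=k$ and $J_w\cap k=0$, Lemma \ref{lem:bracket} shows that all elements of $V\smallsetminus\OO_w$ have the same side.
We denote it by $s_w(V)$, and we put
\[
w(V)=\max_{u\in V}w(u)\geq 1.
\]
We say that $w$ \emph{separates} two frames $V$ and $V'$ if $s_w(V)\neq s_w(V')$.

\subsection{Relative position of two walls}

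\begin{lem}\label{lem:unique}
Let $w,w'$ be walls with $\OO_{w'}\subset\OO_w$.
Then $\OO_{w'}=\OO_w$.
If moreover $L_{w'}\subset L_w$, then $w'=w$.
\end{lem}

\begin{proof}
Both rings have transcendence degree $m$, so every $z\in\OO_w$ satisfies a nontrivial equation $\sum c_jz^j=0$ with $c_j\in\OO_{w'}$.
If $w'(z)$ were positive, the nonzero terms would have distinct $w'$-degrees.
Hence $z\in\OO_{w'}$.

Both functions now extend to the localization of $A$ at $\OO_w\smallsetminus\{0\}$.
If $L_{w'}\subset L_w$, these two modules span the same three-dimensional space over $\Frac(\OO_w)$.
So $w'=w$ by Lemma \ref{lem:intrinsic}.
\end{proof}

Given distinct walls $w$ and $w'$, we define a side $s_w(w')$ of $w$ as follows.
By Lemma \ref{lem:unique}, exactly one of two cases occurs.

a) There is an element $v\in\OO_{w'}$ with $w(v)\geq1$.

b) We have $\OO_{w'}=\OO_w$, and there is an element $v\in L_{w'}$ with $w(v)\geq2$.

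\noindent In both cases $v$ is ad-nilpotent, and we put $s_w(w')=s_w(v)$.
By Lemma \ref{lem:bracket} this does not depend on $v$: two choices commute in case a), and have their bracket in $\OO_w$ in case b).

\begin{prop}\label{prop:pingpong}
Let $w\neq w'$ be walls and let $V$ be a frame.
If $s_w(V)\neq s_w(w')$, then $w'(V)>w(V)$.
Consequently, every frame $V$ satisfies $s_w(V)=s_w(w')$ or $s_{w'}(V)=s_{w'}(w)$.
\end{prop}

\begin{proof}
Choose $u\in V$ with $w(u)=w(V)=d$, and choose $v$ as above.
By Lemma \ref{lem:bracket}, the element $z=(\ad v)^d(u)$ is nonzero, and $w(z)=d(w(v)-1)$.

In case a), the inequality \eqref{eq:deg} for $w'$ gives $0\leq w'(z)\leq w'(u)-2d$.
In case b) we have $w(z)>0$, so $z$ does not belong to $\OO_w=\OO_{w'}$.
Then \eqref{eq:deg} gives $1\leq w'(z)\leq w'(u)-d$.
In both cases $w'(u)>d$.

If both equalities in the last assertion failed, we would get $w'(V)>w(V)>w'(V)$.
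\end{proof}

\section{A free quotient of the automorphism group}\label{sec:free}

We now attach a word to each pair of frames and show that this defines a homomorphism on $G$.
We then compute it on the automorphisms $\varphi_{P,Q}$ and prove the two theorems.

\subsection{The word of a pair of frames}

For a frame $V$, let $V^D$ be the span of the products of $D$ elements of $V$.
These subspaces increase with $D$ and exhaust $A$.
The degree of $g\in G$ is the least $D$ such that $g(V_0)\subset V_0^D$.

\begin{lem}\label{lem:finite}
Let $V,V'$ be frames with $V'\subset V^D$.
At most $D$ walls separate $V$ and $V'$.
They can be numbered $w_1,\dots,w_N$ in such a way that
\[
w_1(V)<\dots<w_N(V),\qquad w_1(V')>\dots>w_N(V').
\]
\end{lem}

\begin{proof}
Let $w\neq w'$ be separating walls.
One of the two frames, say $V$, satisfies $s_w(V)\neq s_w(w')$.
By Proposition \ref{prop:pingpong}, we have $w'(V)>w(V)$ and $s_{w'}(V)=s_{w'}(w)$.
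Hence $s_{w'}(V')\neq s_{w'}(w)$, which gives $w(V')>w'(V')$.
So the separating walls take distinct values on $V$ and distinct values on $V'$, in opposite orders.

For a separating wall $w$, choose $u\in V'$ with $w(u)=w(V')$, and choose $v\in V\smallsetminus\OO_w$.
Then $(\ad v)^{w(u)}(u)\neq0$ by Lemma \ref{lem:bracket}, whereas $(\ad v)^{D+1}$ vanishes on $V^D$.
Thus $1\leq w(V')\leq D$, and there are at most $D$ such walls.
\end{proof}

We write $\langle w,s\rangle$ for the $G$-orbit of a pair consisting of a wall and one of its sides.
Let $\mathcal F$ be the free group on the set of these orbits.
With the numbering of Lemma \ref{lem:finite}, put
\[
c(V,V')=\prod_{i=1}^{N}\langle w_i,s_{w_i}(V)\rangle^{-1}\langle w_i,s_{w_i}(V')\rangle\in\mathcal F,
\]
the factors being written from left to right.
Clearly $c(gV,gV')=c(V,V')$ for all $g\in G$.

\begin{prop}\label{prop:cocycle}
For any three frames, $c(V_1,V_2)\,c(V_2,V_3)=c(V_1,V_3)$.
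Hence
\[
\rho\colon G\to\mathcal F,\qquad \rho(g)=c(V_0,gV_0)
\]
is a homomorphism.
\end{prop}

\begin{proof}
Say that a wall has type $i\in\{1,2,3\}$ if it separates $V_i$ from the two other frames but does not separate these.
Say that it has type $0$ if the three sides are distinct.
For $i\neq j$, the walls separating $V_i$ and $V_j$ are those of types $i$, $0$ and $j$.

Let $\{i,j,l\}=\{1,2,3\}$.
We claim that if $w$ has type $i$ or $0$, and if $w'\neq w$ has type $j$ or $0$, then $w(V_i)<w'(V_i)$.
Otherwise, Lemma \ref{lem:finite} gives $w(V_i)>w'(V_i)$ and $w'(V_j)>w(V_j)$.
By Proposition \ref{prop:pingpong}, this forces
\[
s_w(V_i)=s_w(w'),\qquad s_{w'}(V_j)=s_{w'}(w).
\]
But $w$ separates $V_l$ from $V_i$, and $w'$ separates $V_l$ from $V_j$.
So $V_l$ contradicts the last assertion of Proposition \ref{prop:pingpong}, and the claim is proved.

In particular there is at most one wall $w_0$ of type $0$.
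Put $e_i=\langle w_0,s_{w_0}(V_i)\rangle$ if it exists, and $e_i=1$ otherwise.
Let $\gamma_i$ be the product of the elements $\langle w,s_w(V_i)\rangle^{-1}\langle w,s_w(V_j)\rangle$ over the walls of type $i$, in increasing order of $w(V_i)$.
It does not depend on the choice of $j\neq i$.

By the claim, the walls occur in $c(V_i,V_j)$ in the following order: those of type $i$, then $w_0$, then those of type $j$.
By Lemma \ref{lem:finite}, the last ones occur in decreasing order of $w(V_j)$.
Therefore
\[
c(V_i,V_j)=(\gamma_ie_i^{-1})(\gamma_je_j^{-1})^{-1},
\]
which gives the first assertion.
Finally, $\rho(gh)=c(V_0,gV_0)\,c(gV_0,ghV_0)=\rho(g)\rho(h)$.
\end{proof}

\begin{prop}\label{prop:kernel}
The kernel of $\rho$ contains the automorphisms listed in Theorem \ref{th:main}.
\end{prop}

\begin{proof}
(1) By Lemma \ref{lem:finite}, the word $\rho(g)$ has length at most $2\deg g$.
If $g$ is locally finite, the powers of $\rho(g)$ thus have bounded length.
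In a free group this implies $\rho(g)=1$.

(2) Suppose that $g(C)=C$, where $C=k[t_1,\dots,t_m,p]$, and let $w$ be a wall.
Since $C$ has transcendence degree $m+1$, it is not contained in $\OO_w$.
The algebra $C$ is generated by $C\cap V_0$, and also by $C\cap gV_0$.
So each of these subspaces contains an element outside $\OO_w$.
These two elements commute, so they have the same side by Lemma \ref{lem:bracket}.
Hence no wall separates $V_0$ and $gV_0$.

(3) Each of $g=g_1\otimes \mathrm{id}$ and $g=\mathrm{id}\otimes g_2$ fixes two standard generators which do not commute.
For any wall $w$, one of them lies outside $\OO_w$, and it belongs to $V_0\cap gV_0$.
Again no wall separates $V_0$ and $gV_0$.
\end{proof}

\subsection{Automorphisms crossing a single wall}

\begin{prop}\label{prop:single}
Let $w=w_{P,Q}$ and $\varphi=\varphi_{P,Q}$.
Then $w$ is the only wall separating $V_0$ and $\varphi V_0$, and
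\[
\rho(\varphi)=\langle w,Kx\rangle^{-1}\langle w,Ky\rangle .
\]
\end{prop}

\begin{proof}
The element $p=(y-bP(x))/a$ of $V_0$ has side $Kx$.
The element $\tp=(x-aQ(y))/b$ of $\varphi V_0$ has side $Ky$.
It remains to show that any separating wall $w'$ equals $w$.

Each $t_i$ belongs to both frames, hence to $\OO_{w'}$.
So $\OO_{w'}=\OO$ by Lemma \ref{lem:unique}.
The four elements $p,x,y,\tp$ are ad-nilpotent and lie outside $\OO$, so each has a side for $w'$.
The first and the last sides differ, hence so do two consecutive ones.
By \eqref{eq:brackets}, the brackets of consecutive elements are $b$, $ab$ and $a$, up to sign.
By Lemma \ref{lem:bracket}, the two elements in question lie in $L_{w'}$ and their bracket lies in $J_{w'}$.

The ideal $J_{w'}$ is generated by a product of two primes of $\OO$, so it contains neither $a$ nor $b$.
The two elements are therefore $x$ and $y$.
Thus $L_w\subset L_{w'}$, and $w'=w$ by Lemma \ref{lem:unique}.
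\end{proof}

To distinguish orbits, we use the plane curves defined by the congruences \eqref{eq:cong}.

\begin{lem}\label{lem:orbits}
Let $(x,y)$ and $(x_1,y_1)$ be the pairs \eqref{eq:xy} associated with $(P,Q)$ and $(P_1,Q_1)$, where $\deg P\geq\max(\deg P_1,\deg Q_1)$.
Suppose that $gw_{P,Q}=w_{P_1,Q_1}$ for some $g\in G$.
\begin{enumerate}
\item For $S=P_1$ or $S=Q_1$, we have $\deg S=\deg P$ and
\[
P(\alpha T+\beta)=\gamma S(T)+\delta T+\varepsilon
\]
with coefficients in a field extension of $k$ and $\alpha\neq0$.
\item If $\deg P>\deg Q_1$, then $g$ does not map the side $Kx$ to the side $Ky_1$.
\end{enumerate}
\end{lem}

\begin{proof}
The automorphism $g$ preserves $\OO$, its centralizer $B$, and the ideal $ab\OO$.
So $\pi=g(a)$ is a scalar multiple of $a$ or of $b$.
Let $\kappa=\Frac(\OO/\pi)$.
In $B\otimes_\OO\kappa$, the image of $(x_1,y_1)$ is $(T,P_1(T))$ in the first case and $(Q_1(T),T)$ in the second, for an element $T$ transcendental over $\kappa$ (see the proof of Lemma \ref{lem:low}).
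Put $S=P_1$ or $S=Q_1$ accordingly.

The elements $1,g(x),g(y)$ form a basis of $\OO\oplus\OO x_1\oplus\OO y_1$.
So their images $1,X,Y$ form a basis of $\kappa\oplus\kappa T\oplus\kappa S(T)$.
By \eqref{eq:cong} we have $Y=P(X)$, whence
\[
\deg P\cdot\deg_TX=\deg_TY\leq\deg S\leq\deg P.
\]
Thus $\deg_TX=1$ and $\deg S=\deg P$, which gives (1).

If $\deg P>\deg Q_1$, we must be in the first case.
If $g$ mapped $Kx$ to $Ky_1$, then $g(x)$ would lie in $\OO\oplus\OO y_1$.
So $X$ would lie in $\kappa\oplus\kappa P_1(T)$, which contains no polynomial of degree $1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}]
Let $\Lambda\subset k$ be a set of representatives of $k$ modulo $\pm1$.
It has cardinality $|k|$.
For $\lambda\in\Lambda$, denote by $w_\lambda,x_\lambda,y_\lambda,\varphi_\lambda$ the objects associated with
\[
P=T^5+T^3+\lambda T^2,\qquad Q=T^2,
\]
and put $e_\lambda=\langle w_\lambda,Kx_\lambda\rangle$.

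Suppose that $w_\lambda$ and $w_\mu$ lie in the same orbit.
We compare coefficients in Lemma \ref{lem:orbits}(1).
Those of $T^4$ give $\beta=0$.
Those of $T^5$ and $T^3$ give $\alpha^5=\gamma=\alpha^3$, so $\gamma=\alpha=\pm1$.
Those of $T^2$ give $\lambda=\pm\mu$.
The $e_\lambda$, $\lambda\in\Lambda$, are therefore distinct generators of $\mathcal F$.
By Lemma \ref{lem:orbits}(2), none of them equals an orbit $\langle w_\mu,Ky_\mu\rangle$.

Now compose $\rho$ with the projection of $\mathcal F$ onto the free group on the $e_\lambda$ which kills all other generators.
By Proposition \ref{prop:single}, the composite maps $\varphi_\lambda$ to $e_\lambda^{-1}$, so it is surjective.
We conclude by Proposition \ref{prop:kernel}.
\end{proof}

\subsection{Finite subgroups}

Here we choose $P$ and $Q$ so that the two special fibers can be exchanged.

\begin{proof}[Proof of Theorem \ref{th:finite}]
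Let $\zeta\in k$ with $\zeta^2=-1$.
For $\lambda\in k$, take
\[
P=T^{11}+T^7+\lambda T^3,\qquad Q=-P,\qquad w=w_{P,Q}.
\]
Let $\tau$ be the $K$-linear automorphism $(x,y)\mapsto(\zeta x,-\zeta y)$ of $B_K$.
Let $\sigma$ be the automorphism of $B_K$ which changes the sign of $t_1$, fixes the other $t_i$, and maps $(x,y)$ to $(y,-x)$.
It is well defined because it exchanges $a$ and $b$, and so respects the relation $[x,y]=ab$.
The group $H$ generated by $\sigma$ and $\tau$ is the quaternion group.
From \eqref{eq:xy} and \eqref{eq:tilde} we get
\[
\tau(p)=-\zeta p,\qquad\tau(q)=\zeta q,\qquad\sigma(p)=-\tp,\qquad\sigma(q)=-\tq .
\]
So $H$ preserves $B$.
Moreover, $\tau|_B$ extends to a linear automorphism of $A$, and $\sigma|_B$ extends to the composite of a linear automorphism and $\varphi_{P,Q}$.

Let $\Gamma\subset G$ be the group of all extensions of elements of $H$ from $B$ to $A$.
The kernel of the surjection $\Gamma\to H$ consists of the automorphisms $\partial_i\mapsto\partial_i+c_i$, where $c_i\in\OO$ and $\sum c_i\,dt_i$ is closed.
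This kernel is a $\mathbb{Q}$-vector space and $H$ is finite, so the extension splits.
Let $H_\lambda\subset\Gamma$ be the image of a section.

The group $H_\lambda$ preserves $\OO_w$ and $L_w$, so it fixes $w$ by Lemma \ref{lem:unique}.
The only sides fixed by $\tau$ are $Kx$ and $Ky$, and $\sigma$ exchanges them.
Thus $H_\lambda$ fixes no side of $w$.
It cannot preserve a frame $V$, since it would then fix $s_w(V)$.
So it is not conjugate to a group of affine automorphisms.

Similarly, $H_\lambda$ fixes no wall $w'\neq w$, since it would then fix $s_w(w')$.
If $H_\lambda$ and $H_\mu$ are conjugate, the corresponding walls therefore lie in the same orbit.
We apply Lemma \ref{lem:orbits}(1), where after changing the sign of $\gamma$ we may take $S=T^{11}+T^7+\mu T^3$.
The coefficients of $T^{10}$ give $\beta=0$.
Those of $T^{11}$ and $T^7$ give $\alpha^4=1$ and $\gamma=\alpha^3$.
Those of $T^3$ then give $\lambda=\mu$.
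\end{proof}

\section{Examples}\label{sec:ex}

We write down an automorphism in rank two to which our results apply.
We then illustrate why all the translates of a wall have to be taken into account.

\subsection{An explicit automorphism in rank two}

Take $n=2$, write $t=t_1$ and $\partial=\partial_1$, and let $P=T^3$ and $Q=T^2$.
With $a=(1+t)/2$ and $b=(1-t)/2$, we have
\[
x=p^2+bq,\qquad y=ap+bx^3,\qquad \tp=\frac{x-ay^2}{b},\qquad \tq=\frac{\tp^{\,3}-y}{a}.
\]
One passes from $(p,q)$ to $(\tp,\tq)$ by four triangular substitutions and three rescalings over $K$.
Correcting $\partial$ at each step so that it commutes with the new pair, one finds that $\partial+h$ commutes with $\tp$ and $\tq$, where
\[
h=\frac{x^4-y^3}{2ab}+\frac{x^4-\tp^{\,4}}{8a^2}+\frac{p^3-y^3}{6b^2}\in B_K .
\]
This holds both in $A_2$ and in $P_2$.
An element $h$ with this property is unique modulo $K$, so Lemma \ref{lem:ext} shows that $h\in B+K$.
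If $h_0\in K$ is the constant term of $h$ in the basis $p^iq^j$, then
\[
\varphi\colon(t,\partial,p,q)\longmapsto(t,\ \partial+h-h_0,\ \tp,\ \tq)
\]
is an automorphism of $A$.
By Proposition \ref{prop:single} and Lemma \ref{lem:orbits}(2), we have $\rho(\varphi)\neq1$.
So no nonzero power of $\varphi$ is a product of locally finite automorphisms.

\subsection{Exponentials which cross walls}

Let $w=w_{P,Q}$ and $r=\deg P$.
Let $\ell\in\OO x+\OO y$ be a nonzero element whose side is not $Kx$.
The derivation $\ad(\ell^3)$ is the composite of $\ad\ell$ with an operator which commutes with it.
So it is locally nilpotent, and its $(r+1)$-st power kills $p$, which has degree $r$.

Put $g=\exp(\ad(\ell^3))$.
By Lemma \ref{lem:bracket} and its proof, the symbol of $g(p)$ is a nonzero $K$-multiple of $\ell^{2r}$.
Hence $s_w(gV_0)=K\ell$.
Every side of $w$ is thus the side of a frame, and a single exponential moves $V_0$ to any prescribed side, including $Ky$.
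However, the wall $gw$ also separates $V_0$ and $gV_0$, as one sees by applying the same computation to $g^{-1}$.
Its contribution to $\rho(g)$ is $\langle w,K\ell\rangle^{-1}\langle w,Kx\rangle$, which is the inverse of the contribution of $w$.

\end{document}
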